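# The diffuson cascade in reversible lattice gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that density waves in a class of reversible lattice gases relax as a stretched exponential, as predicted by Delacrétaz. For interacting random walks on $\mathbb Z^d$, $d\ge2$, with typical finite range rates, the intermediate scattering function satisfies $-\log S(k,t)\asymp\min\{|k|^2t,\,|k|\sqrt{t\log(2+t)}\}$. In dimension one we obtain the stretching exponent $1/2$, also for a family of exclusion processes. The upper bounds on $S$ require no smallness, genericity or gradient condition.

**Contents**

1. Introduction
2. The setting
3. Upper bounds
4. Lower bounds
5. Exclusion processes

A. Appendix

## 1 – Introduction

Denote by $\eta_x(t)$ the number of particles at site $x\in\mathbb Z^d$ and time $t$ in a conservative lattice gas. The gas is started from a reversible product measure $\nu$ with one-site variance $\chi$. We consider its *intermediate scattering function* $S$, defined by
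$$
\operatorname{Cov}\big(\eta_x(t),\eta_0(0)\big)=\chi\int_{\mathbb T}e^{ik\cdot x}\,S(k,t)\,dk ,\tag{1.1}
$$
where $\mathbb T$ is the torus $[-\pi,\pi)^d$ with its normalized measure. It gives the relative amplitude at time $t$ of a weak density wave of wave vector $k$.

Linear hydrodynamics predicts $S(k,t)\approx e^{-D|k|^2t}$. Interactions, however, let one wave split into $n$ waves of wave vector close to $k/n$, which together decay at the slower rate $D|k|^2/n$. At fixed $k\neq0$, the late time behaviour therefore involves processes of unbounded order, and no finite order of perturbation theory describes it.

The linear prediction is a theorem in the limit $k\to0$ with $|k|^2t$ fixed. We refer to the books [23, 17] of Spohn and Kipnis & Landim, and to Funaki [10] for non-gradient exclusion processes. The polynomial relaxation of local observables was established by Bertini & Zegarlinski [3], by Janvresse, Landim, Quastel & Yau [15] and, in the non-gradient case, by Gu & Yang [12]. These results do not resolve quantities as small as $S(k,t)$ at fixed $k$.

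On the physics side, mode coupling in diffusive systems was studied by van Beijeren [2], and the two-wave contribution was computed by Chen-Lin, Delacrétaz & Hartnoll [6]. Delacrétaz [8, 9] resummed the $n$-wave contributions heuristically and predicted a *diffuson cascade*
$$
-\log S(k,t)\asymp|k|\sqrt{t\log(1/|k|)}\qquad\text{for }t\gtrsim|k|^{-2}\log(1/|k|).\tag{1.2}
$$
His expansion loses control beyond times of order $|k|^{-2d-2}\log(1/|k|)$. Raj, Glorioso, Gopalakrishnan & Oganesyan [21] tested the conjecture numerically on a one dimensional gas. They observed the power $\sqrt t$, but with a coefficient that appeared not to depend on $k$. McCulloch, Jacoby, von Keyserlingk & Gopalakrishnan [20] found a stretched exponential of a different origin, caused by voids in quantum chains. We know of no earlier proof of either bound in (1.2) for the systems below.

We first consider interacting random walks, a lattice counterpart of the model of Giunti, Gu & Mourrat [11]. Let $c=(c_1,\dots,c_d)$ be positive functions on $\mathbb N^{\mathbb Z^d}$. Each particle at an endpoint of the edge $\{x,x+e_\alpha\}$ crosses it at rate $c_\alpha(\eta_{x+\cdot})$, where $\eta$ is the configuration of the *other* particles. The product Poisson measure $\nu$ of any density $\rho>0$ is reversible.

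We say that $c$ is *admissible* if $c_-:=\min_\alpha\inf c_\alpha>0$ and each $c_\alpha$ has an expansion
$$
c_\alpha=\sum_{n}u_n\prod_{x\in\Lambda_n}\mathbf 1_{\eta_x=j_{n,x}},\qquad \sup_{n,x}j_{n,x}<\infty,\qquad\sum_n|u_n|\,e^{\delta|\Lambda_n|}<\infty,\tag{1.3}
$$
for some finite sets $\Lambda_n$ and some $\delta>0$. We say that $c$ has *finite range* if it depends on finitely many of the variables $\min(\eta_x,j)$, for some $j$. Positive finite range rates are admissible. Set
$$
\Phi:=\min\Big\{|k|^2t,\ |k|\sqrt{t\log(2+t)}\Big\},\qquad
\Psi:=\min\Big\{|k|^2t,\ |k|\sqrt{t\log(2+1/|k|)}\Big\}.
$$

**1 – Theorem.** *For every admissible $c$ there is $\kappa>0$ such that, for all $k\ne0$ and $t>0$,*
$$
S(k,t)\le e^{-\kappa\Phi}\quad\text{if }d\ge2,\qquad\qquad S(k,t)\le e^{-\kappa\Psi}\quad\text{if }d=1 .
$$

A converse must exclude some rates, since the decay is exponential for $c=1$. For $m\ge1$ define
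$$
b^{(m)}_\alpha(\eta):=\prod_{j=1-m}^{m}\mathbf 1_{\eta_{je_\alpha}=0}.
$$
Our simplest example is $c=1+\varepsilon b^{(1)}$, with $\varepsilon>-1$. Here a particle crosses an edge at rate $1+\varepsilon$ when it is alone on that edge, and at rate $1$ otherwise.

**2 – Theorem.** *Consider one of the following families of rates.*

*(a) The dimension is arbitrary, and the parameter $c$ ranges over the positive elements of a finite dimensional affine space of finite range rates containing the line $1+\mathbb R\,b^{(1)}$. Set $\Xi:=\Phi$.*

*(b) One has $d=1$ and $c=1+\varepsilon\sum_{m\ge1}r^mb^{(m)}$, with parameters $|\varepsilon|<1$ and $|r|<1/2$. Set $\Xi:=\Psi$.*

*For every compact set $K$ of parameters there are $C,\kappa>0$ such that, for all $k\ne0$, $t>0$ and $A>0$, the parameters in $K$ for which*
$$
S(k,t)<e^{-A\,\Xi}
$$
*form a set of Lebesgue measure at most $Ce^{-\kappa A}$.*

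**3 – Corollary.** *Fix $k\neq0$. For almost every parameter in either family one has, as $t\to\infty$,*
$$
\frac{\log(-\log S)}{\log t}\to\frac12,\qquad\liminf\frac{-\log S}{\Xi}<\infty,\qquad-\log S=O(\Xi\log\log t).
$$

Theorems 1 and 2 give (1.2), with its crossover time and its dependence on $k$, for typical finite range rates. This holds in every dimension, up to times given by any fixed power of $1/|k|$. For the family (b) the law (1.2) holds at all later times too. For $d\ge2$ it eventually fails for every admissible rate, and the typical order is $|k|\sqrt{t\log t}$.

Our second class is that of speed-change exclusion processes. Now $\eta\in\{0,1\}^{\mathbb Z^d}$ and $\nu$ is the Bernoulli measure of density $\rho\in(0,1)$. The occupations of $x$ and $x+e_\alpha$ are exchanged at rate $c_\alpha(\eta_{x+\cdot})$, where $c_\alpha$ does not depend on $\eta_0$ or $\eta_{e_\alpha}$.

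**4 – Theorem.** *For every exclusion process with admissible rates, in any dimension, there is $\kappa>0$ such that, for all $k\ne0$ and $t>0$,*
$$
S(k,t)\le\exp\big(-\kappa\min\{|k|^2t,\,|k|\sqrt t\,\}\big).
$$
*For $d=1$ and $c=1+\varepsilon\sum_{m\ge1}r^m\prod_{x=2}^{m+1}(1-\eta_x)$, with $|\varepsilon|<1$ and $|r|<1/2$, the conclusions of Theorem 2 and Corollary 3 hold with $\Xi=\Psi$.*

In this hard core family the coefficient of $\sqrt t$ thus tends to zero with $k$, in measure with respect to the parameters.

Three points remain open:

- We do not identify the exceptional rates.
- For finite range walks in dimension one, our bounds at fixed $k$ differ by a factor $\sqrt{\log t}$.
- Our lower bound for exclusion uses exponentially decaying interactions. It does not cover finite range exclusion rates, nor the model simulated in [21].

The upper bounds use exponential weights, in the manner of Combes & Thomas [7] and Agmon [1], together with Schonbek's Fourier splitting [22]. Weights in the chaos degree go back to Landim, Olla & Varadhan [18]. The logarithm in Theorem 1 requires a new weight, which ranks the waves by their energy and obeys a Hardy inequality. For the lower bounds we let the rates be complex and compute one Taylor coefficient. We then spread the resulting estimate by subharmonicity, in the spirit of Herman [13].

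***Organization of the work –*** Section 2 represents $S(k,t)$ in a Fock space and contains two general lemmas. Theorem 1 is proved in Section 3, Theorem 2 and its corollary in Section 4, and Theorem 4 in Section 5. Two classical tools are recalled in Appendix A.

***Notations –*** *We write $p^\alpha$ for the coordinates of $p\in\mathbb T$ and set*
$$
\omega(p):=\sum_\alpha|e^{ip^\alpha}-1|^2 .
$$
*One has $4|p|^2/\pi^2\le\omega(p)\le\min(|p|^2,4d)$, and $\sqrt\omega$ is subadditive. The positive constants $C,\kappa$ may change from line to line. They depend only on $d$, $\rho$ and the rates or the family under consideration. Scalar products are linear in their second argument.*

## 2 – The setting

### 2.1 – Fock space and its fibres.

We treat the Poisson model here. Set
$$
\tau_xf(\eta):=f(\eta_{x+\cdot}),\qquad a_xf(\eta):=\sqrt\rho\,\big(f(\eta+\delta_x)-f(\eta)\big).
$$
The equilibrium dynamics is the symmetric Markov semigroup associated with the closure, from polynomials in finitely many $\eta_x$, of the form
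$$
\mathcal E(f):=\sum_{x,\alpha}\nu\big[\,\tau_xc_\alpha\,|(a_{x+e_\alpha}-a_x)f|^2\,\big].
$$

Let $\Gamma$ be the set of finite subsets of $\mathbb T$. We give mass $1$ to $\emptyset$ and use the measure $dp_1\cdots dp_n/n!$ on $n$-point sets. By the Poisson chaos expansion [19, Chapter 18], the formula
$$
f(\{p_1,\dots,p_n\}):=\sum_{x_1,\dots,x_n}\nu[a_{x_1}\cdots a_{x_n}f]\,e^{-i\sum_jp_j\cdot x_j}\tag{2.1}
$$
identifies $L^2(\nu)$ unitarily with $\mathcal F:=L^2(\Gamma)$. In this representation $\tau_x$ is multiplication by $e^{-iP(\gamma)\cdot x}$, where $P(\gamma):=\sum_{p\in\gamma}p$, and
$$
a_xf(\gamma)=\int_{\mathbb T}e^{ip\cdot x}f(\gamma\cup p)\,dp,\qquad a_x^*f(\gamma)=\sum_{p\in\gamma}e^{-ip\cdot x}f(\gamma\setminus p).
$$

Let $\Gamma_k$ be the set of nonempty $\gamma$ with $P(\gamma)=k$, with the measure $dp_1\cdots dp_{n-1}/n!$ on $n$-point sets. Put $\mathcal F_k:=L^2(\Gamma_k)$. By symmetry one has
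$$
\int_{\Gamma}\sum_{p\in\gamma}G(p,\gamma\setminus p)=\int_\Gamma\int_{\mathbb T}G(p,\gamma)\,dp,\qquad
\int_{\Gamma_k}\sum_{p\in\gamma}G(p,\gamma\setminus p)=\int_\Gamma G\big(k-P(\gamma),\gamma\big).\tag{2.2}
$$
Define an operator $\nabla$ from $\mathcal F_k$ to $\mathcal F^d$ by
$$
\nabla_\alpha f(\gamma):=(e^{ip^\alpha}-1)\,f(\gamma\cup p),\qquad p=k-P(\gamma).
$$
By (2.2), the operator $H_0:=\nabla^*\nabla$ is multiplication by $\Omega(\gamma):=\sum_{p\in\gamma}\omega(p)$. Denote by $H_c$ the operator of the closed form
$$
\langle\nabla f,c\nabla f\rangle=\sum_\alpha\langle\nabla_\alpha f,c_\alpha\nabla_\alpha f\rangle,
$$
whose domain is that of $H_0^{1/2}$. Here $c_\alpha$ acts by multiplication in $L^2(\nu)$. Last, let $w\in\mathcal F_k$ be the indicator of the one-point set $\{k\}$. It satisfies
$$
\|w\|=1,\qquad H_0w=\omega(k)w,\qquad\nabla_\alpha w=(e^{ik^\alpha}-1)\mathbf 1,\tag{2.3}
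$$
where $\mathbf 1$ is the constant function in $L^2(\nu)$.

**5 – Proposition.** *Identity (1.1) holds with*
$$
S(k,t)=\langle w,e^{-tH_c}w\rangle=\|e^{-tH_c/2}w\|^2 .\tag{2.4}
$$

*Proof –* The orthogonal complement of the constants is the direct integral of the $\mathcal F_k$. If $f_k$ is the restriction of $f$ to $\Gamma_k$, then
$$
\tau_{-x}(a_{x+e_\alpha}-a_x)f=\int e^{ik\cdot x}\,\nabla_\alpha f_k\,dk.
$$
Parseval's identity gives $\mathcal E(f)=\int\langle\nabla f_k,c\nabla f_k\rangle\,dk$, so the semigroup acts as $e^{-tH_c}$ in each fibre. Finally, $(\eta_x-\rho)/\sqrt\rho$ has fibres $e^{-ik\cdot x}w$. ▷

Identity (1.1) determines $S(\cdot,t)$ up to a null set, and we always use the version (2.4). It is the Laplace transform of a probability measure. Hence $-\log S$ is a nondecreasing concave function of $t$ that vanishes at $0$, and Jensen's inequality gives
$$
-\log S(k,t)\le\|c\|_\infty|k|^2t.\tag{2.5}
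$$

### 2.2 – Weights and complex rates.

The next two lemmas use only the structure $H_c=\nabla^*c\nabla$ and (2.3)–(2.4), so they will also apply to exclusion processes.

**6 – Lemma.** *Let $V\ge1$ and $W\ge1$ be bounded self-adjoint operators on $\mathcal F$ and $\mathcal F_k$ respectively. Assume that $W$ commutes with $H_0$, that $Ww=w$, and that*
$$
\|Vc_\alpha V^{-1}-c_\alpha\|\le\epsilon,\qquad\|(V^{\mp1}\nabla W^{\pm1}-\nabla)f\|\le\epsilon\|\nabla f\|,\qquad H_0\ge\lambda\,(1-e^{-2h}W^2)
$$
*for all $\alpha$, all $f$ in the form domain, and some $\lambda,h>0$. If $\epsilon$ is small enough, depending only on $c_-$ and $\|c\|_\infty$, then*
$$
S(k,t)\le e^{-c_-\lambda t}+e^{-2h}.
$$

*Proof –* For $g$ in the form domain and $\epsilon$ small one has
$$
\operatorname{Re}\langle\nabla Wg,c\nabla W^{-1}g\rangle=\operatorname{Re}\big\langle V^{-1}\nabla Wg,\,(VcV^{-1})\,V\nabla W^{-1}g\big\rangle\ge(c_--C\epsilon)\|\nabla g\|^2\ge0 .
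$$
Let $f_s:=e^{-sH_c}w$. Taking $g=Wf_s$ shows that $\|Wf_s\|^2$ is nonincreasing, hence at most $1$. It follows that
$$
\frac d{ds}\|f_s\|^2\le-2c_-\|\nabla f_s\|^2\le-2c_-\lambda\big(\|f_s\|^2-e^{-2h}\big).
$$
We integrate this inequality up to $s=t/2$. ▷

For bounded complex rates with $\inf\operatorname{Re}c>0$, the form $\langle\nabla f,c\nabla f\rangle$ is closed and sectorial. We fix $t$ and set
$$
\tau:=t/2,\qquad F(c):=e^{-\tau H_c}w .
$$

**7 – Lemma.** *One has $\|F(c)\|\le1$, and $F$ is holomorphic along holomorphic families of rates in $L^\infty$. For bounded $b$, the derivative $F'[b]$ of $F(1+\varepsilon b)$ at $\varepsilon=0$ satisfies*
$$
\langle g,F'[b]\rangle=-\sum_\alpha(e^{ik^\alpha}-1)\int_0^\tau e^{-s\omega(k)}\big\langle\nabla_\alpha e^{-(\tau-s)H_0}g,\,b_\alpha\big\rangle\,ds\tag{2.6}
$$
*for all $g$ in the form domain.*

*Proof –* The bound holds because $H_c$ is accretive. A holomorphic family of closed sectorial forms with fixed domain generates a holomorphic family of semigroups [16, Theorems VII.4.2 and IX.2.6].

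Set $f^\varepsilon_s:=e^{-sH_{1+\varepsilon b}}w$. Differentiating $\langle e^{-(\tau-s)H_0}g,f_s^\varepsilon\rangle$ in $s$ gives
$$
\langle g,f^\varepsilon_\tau-f^0_\tau\rangle=-\varepsilon\int_0^\tau\langle\nabla e^{-(\tau-s)H_0}g,\,b\nabla f_s^\varepsilon\rangle\,ds .
$$
The energy estimate for $f^\varepsilon-f^0$ gives $\int_0^\tau\|\nabla(f_s^\varepsilon-f_s^0)\|^2ds=O(|\varepsilon|^2)$. We divide by $\varepsilon$, let $\varepsilon\to0$ and use (2.3). ▷

## 3 – Upper bounds

We construct weights for Lemma 6. A weight $e^{\beta|\gamma|}$ with $\beta$ small would gain only a constant factor per wave. We need to gain a large factor for each wave of low energy.

### 3.1 – The weight.

Fix $k\neq0$, $0<\lambda\le\omega(k)/2$ and $0<\beta\le1/4$. Set
$$
M:=\lceil\omega(k)/\lambda\rceil-1,\qquad\sigma:=\begin{cases}\omega(k)&(d=1),\\ \lambda&(d\ge2),\end{cases}\qquad R:=(8d/\sigma)^{1/4}>1,
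$$
so that $\omega(k)/2\le\lambda M\le\omega(k)$. Define the nonincreasing function
$$
\varphi(s):=\beta\log_+\frac{R\lambda}{\max(s,\lambda)} .
$$
List the points $p_1,\dots,p_n$ of $\gamma$ by increasing value of $\omega$, and write $s_j:=\omega(p_1)+\dots+\omega(p_j)$. We set
$$
\Theta(\gamma):=\sum_{j\le\min(n,M)}\varphi(s_j),\qquad\widetilde\Theta(\gamma):=\sum_{j\le\min(n-1,M)}\varphi(s_j).
$$
Our weights are $V:=e^{\Theta}$ on $\mathcal F$ and $W:=e^{\widetilde\Theta}$ on $\mathcal F_k$. Both are bounded, and $Ww=w$.

If $\gamma\in\Gamma_k$ has $n$ points, then $\omega(k)\le n\,\Omega(\gamma)$ by subadditivity of $\sqrt\omega$. So $\Omega(\gamma)\le\lambda$ forces $n\ge M+1$, and then $\widetilde\Theta(\gamma)=M\beta\log R$. This proves
$$
H_0\ge\lambda(1-e^{-2h}W^2),\qquad h:=M\beta\log R.\tag{3.1}
$$

**8 – Lemma.** *For $1\le l\le n$ one has*
$$
0\le\widetilde\Theta(\gamma)-\Theta(\gamma\setminus p_l)\le\beta\log(s_n/s_l),\tag{3.2}
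$$
$$
0\le\Theta(\gamma)-\Theta(\gamma\setminus p_l)\le\beta\log R\;\mathbf 1_{l\le M,\ s_l\le R\lambda}.\tag{3.3}
$$

*Proof –* The partial sums $s'_j$ of $\gamma\setminus p_l$ equal $s_j$ for $j<l$, and lie in $[s_j,s_{j+1}]$ for $j\ge l$. Therefore
$$
\widetilde\Theta(\gamma)-\Theta(\gamma\setminus p_l)=\sum_{j=l}^{\min(n-1,M)}\big(\varphi(s_j)-\varphi(s'_j)\big)\in\big[0,\ \varphi(s_l)-\varphi(s_n)\big],
$$
which gives (3.2). Moreover $\Theta(\gamma)-\widetilde\Theta(\gamma)=\mathbf 1_{n\le M}\,\varphi(s_n)$. The difference in (3.3) thus lies in $[0,\varphi(s_l)]$ and vanishes if $l>M$. ▷

The next Hardy inequality is uniform in $R$ and $M$.

**9 – Lemma.** *One has $\|(V^{\mp1}\nabla W^{\pm1}-\nabla)f\|\le3\beta\,\|\nabla f\|$.*

*Proof –* By (2.2) and (3.2), the square of the left hand side is at most
$$
\int_{\Gamma_k}|f(\gamma)|^2\sum_l\omega(p_l)\big((s_n/s_l)^\beta-1\big)^2 .
$$
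Since $\omega(p_l)=s_l-s_{l-1}$, the sum is a lower Riemann sum. It is bounded by
$$
s_n\int_0^1(u^{-\beta}-1)^2du=\frac{2\beta^2}{(1-\beta)(1-2\beta)}\,\Omega(\gamma)\le9\beta^2\,\Omega(\gamma).\qquad▷
$$

### 3.2 – Conjugation of the rates.

**10 – Lemma.** *The operators $Va_x^*V^{-1}-a_x^*$ and $Va_xV^{-1}-a_x$, defined on vectors with finitely many chaos components, have norm at most $C\beta$. The constant depends only on $d$.*

*Proof –* By taking adjoints, it is enough to bound $B:=V^{\pm1}a_x^*V^{\mp1}-a_x^*$. By (3.3),
$$
|Bf(\gamma)|\le(R^\beta-1)\sum_{l\le M,\ s_l\le R\lambda}|f(\gamma\setminus p_l)| .
$$
Set $\mu:=R\lambda/M$. The sum of $\omega(p_l)+\mu$ over these indices $l$ is at most $2R\lambda$. The Cauchy–Schwarz inequality and (2.2) give
$$
\|B\|^2\le2R\lambda\,(R^\beta-1)^2\int_{\mathbb T}\frac{dp}{\omega(p)+\mu}.
$$
For $d=1$ the integral is at most $C\mu^{-1/2}$. For $d\ge2$ it is at most $C\mu^{-1/4}$, because $\omega^{-3/4}$ is integrable. Since $\lambda M\le\omega(k)$, in both cases $R\lambda$ times the integral is at most $CR\sqrt\sigma\le C/R$. Hence
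$$
\|B\|^2\le C\,\frac{(R^\beta-1)^2}{R}\le C\beta^2R^{2\beta-1}\log^2R\le C\beta^2 .\qquad▷
$$

**11 – Proposition.** *If $c$ is admissible and $\beta$ is small enough, depending only on $c$ and $d$, then $\|Vc_\alpha V^{-1}-c_\alpha\|\le C\beta$, uniformly in $k$ and $\lambda$.*

*Proof –* For $z\in\mathbb C$, let $X_z$ be the skew-adjoint closure of $z(a_x^*+\sqrt\rho)-\bar z(a_x+\sqrt\rho)$. The vectors with finitely many chaos components form a core for $X_z$, and $V^{\pm1}$ preserves this core. By Lemma 10, we have $VX_zV^{-1}=X_z+B_z$ with $\|B_z\|\le C\beta|z|$. The Dyson series then gives
$$
\|Ve^{X_z}V^{-1}-e^{X_z}\|\le e^{C\beta|z|}-1\le C\beta|z|\,e^{C|z|}.
$$
Formula (A.1) writes $\mathbf 1_{\eta_x=j}$ as an integral of $e^{X_z}$ against a Gaussian times a polynomial. For the finitely many values of $j$ in (1.3), we get
$$
\|V\mathbf 1_{\eta_x=j}V^{-1}-\mathbf 1_{\eta_x=j}\|\le C_0\beta .
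$$
Conjugation therefore changes a product of $|\Lambda|$ such projections by at most $(1+C_0\beta)^{|\Lambda|}-1$ in norm. This is at most $(C_0\beta/\delta)\,e^{\delta|\Lambda|}$ when $C_0\beta\le\delta$. We conclude by summing in (1.3). ▷

*Proof of Theorem 1 –* Fix $\beta$ small. By (3.1), Lemma 9 and Proposition 11, we can apply Lemma 6. For all $\lambda\le\omega(k)/2$ it gives
$$
S(k,t)\le e^{-c_-\lambda t}+\exp\Big(-\frac{\beta\,\omega(k)}{4\lambda}\log\frac{8d}\sigma\Big).\tag{3.4}
$$
Let $L:=\log(2+t)$ if $d\ge2$, and $L:=\log(2+1/|k|)$ if $d=1$. Write $\Xi:=\min\{|k|^2t,|k|\sqrt{Lt}\}$ and choose
$$
\lambda:=\tfrac12\min\Big\{\omega(k),\sqrt{\omega(k)L/t}\Big\}.
$$
Then $\lambda t\ge\kappa\Xi$ and $\omega(k)/\lambda\ge\kappa|k|\sqrt{t/L}$. We also have $\log(8d/\sigma)\ge\kappa L$. For $d=1$ this follows from $\sigma\le\min(4,|k|^2)$, and for $d\ge2$ from $\sigma\le\min(2d,\sqrt{dL/t})$. Thus (3.4) gives $S\le2e^{-\kappa\Xi}$.

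It remains to remove the factor $2$. Since $L\ge\log2$, we can choose $t_1=C_1/|k|^2$ such that $\kappa\Xi\ge2\log2$ for all $t\ge t_1$. For these times $-\log S\ge\kappa\Xi/2\ge\log2$. For $t\le t_1$, concavity gives
$$
-\log S\ge\frac t{t_1}\log2\ge\frac{\log 2}{C_1}\,\Xi.\qquad▷
$$

## 4 – Lower bounds

### 4.1 – One Taylor coefficient.

**12 – Proposition.** *Let $n\ge2$ and $|k|^2t\ge2$.*

*(a) In any dimension, $\ \|F'[b^{(1)}]\|^2\ge\big(\tfrac{|k|}{Cn}\big)^{Cn}e^{-4|k|^2t/n}$.*

*(b) For $d=1$ and $m=\lfloor n/2\rfloor$, $\ \|F'[b^{(m)}]\|^2\ge\big(\tfrac{|k|}{C}\big)^{n}e^{-4|k|^2t/n}$.*

*Proof –* If $b$ is the indicator that a finite set $\Lambda$ is empty, then $a_xb=-\sqrt\rho\,\mathbf 1_{x\in\Lambda}\,b$. So (2.1) gives
$$
b^{(m)}_\alpha(\gamma)=e^{-2m\rho}\prod_{p\in\gamma}\Big(-\sqrt\rho\;e^{-ip^\alpha/2}D_m(p^\alpha)\Big),\qquad D_m(u):=\frac{\sin(mu)}{\sin(u/2)} .
$$
By (2.6) and (2.2),
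$$
F'[b](\gamma)=-I(\gamma)\sum_\alpha(e^{ik^\alpha}-1)\sum_{p\in\gamma}(e^{-ip^\alpha}-1)\,b_\alpha(\gamma\setminus p),\qquad I(\gamma):=\int_0^\tau e^{-s\omega(k)-(\tau-s)\Omega(\gamma)}ds .
$$

We only use sets $\gamma=\{p_1,\dots,p_n\}$ with $\sum_jp_j=k$ in $\mathbb R^d$ and $|p_j|\le2|k|/n$. For these sets $\Omega(\gamma)\le4|k|^2/n$. Since $\tau|k|^2\ge1$, we get
$$
I(\gamma)\ge\frac{e^{-2|k|^2t/n}}{2|k|^2}.\tag{4.1}
$$
The phases $e^{ik^\alpha/2}\prod_je^{-ip_j^\alpha/2}$ equal $1$, so
$$
|F'[b^{(m)}](\gamma)|=4e^{-2m\rho}\rho^{\frac{n-1}2}\,I(\gamma)\,|J|,\qquad J:=\sum_{\alpha,j}\sin\frac{k^\alpha}2\,\sin\frac{p_j^\alpha}2\,\prod_{l\ne j}D_m(p_l^\alpha).\tag{4.2}
$$

(a) Here $D_1(u)=2\cos(u/2)$. When all the $p_j$ equal $k/n$, the inequality $\cos^{n-1}(\pi/2n)\ge1/2$ gives
$$
2^{1-n}J\ge\frac{|k|^2}{2\pi^2}\ge\frac{|k|^2}{20}.
$$
The gradient of $2^{1-n}J$ with respect to each $p_l$ has norm at most $n|k|/4$. Suppose that $|p_j-k/n|\le|k|/(20n^2)$ for all $j<n$. The displacements of the $n$ points then sum to at most $|k|/(10n)$, so $2^{1-n}J\ge|k|^2/40$. These sets have measure at least $(\kappa|k|/n^2)^{d(n-1)}/n!$ in $\Gamma_k$. The claim follows from (4.1) and (4.2).

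(b) By symmetry we may assume $k>0$. Take all the $p_j$ in $[k/2n,\,3k/2n]$. Then $mp_j\le3\pi/4$, so $D_m(p_j)\ge m/2\ge n/6$, and
$$
J\ge(k/\pi)^2\,(n/6)^{n-1}.
$$
A sum of $n-1$ independent uniform variables on $[-\frac12,\frac12]$ is symmetric and unimodal, so it lies in $[-\frac12,\frac12]$ with probability at least $1/n$. Our sets therefore have measure at least $(k/2\pi n)^{n-1}/(n\cdot n!)$. The factor $n^{2(n-1)}$ in $J^2$ compensates the factor $n^n\,n!$ up to $C^n$. The claim follows again from (4.1) and (4.2). ▷

### 4.2 – From complex to real rates.

*Proof of Theorem 2 –* Write $\Xi=\min\{|k|^2t,|k|\sqrt{Lt}\}$, with $L=\log(2+t)$ in case (a) and $L=\log(2+1/|k|)$ in case (b). If $|k|^2t\le4L$, then (2.5) gives $-\log S\le C\Xi$ on all of $K$, and we are done.

Otherwise set $n:=\lfloor|k|\sqrt{t/L}\rfloor\ge2$. One has
$$
|k|^2t\ge2,\qquad nL\le\Xi,\qquad|k|^2t/n\le2\,\Xi .
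$$
In case (a) we also have $\log(Cn/|k|)\le CL$. In both cases, the lower bound of Proposition 12 is thus at least $e^{-C\Xi}$.

We now complexify the parameters. In case (a), let $U$ be the convex open set $\{\inf\operatorname{Re}c>0\}$ in the complexified affine space, and let $K_1:=\{1+\varepsilon b^{(1)}\,;\,|\varepsilon|=\frac12\}$. Cauchy's inequality gives
$$
\|F'[b^{(1)}]\|\le2\sup_{K_1}\|F\|.
$$
In case (b), let $U$ be the polydisc $\{|\varepsilon|<1,\ |r|<\frac12\}$, on which $\|c-1\|_\infty<1$. Let $K_1:=\{|\varepsilon|=\frac12,\ |r|=\frac14\}$. By (2.6), the coefficient of $\varepsilon r^m$ in the Taylor series of $F$ is $F'[b^{(m)}]$, so
$$
\|F'[b^{(m)}]\|\le2\cdot4^m\sup_{K_1}\|F\|,\qquad 4^m\le e^{C\Xi}.
$$

By Lemma 7, the function $u:=\Xi^{-1}\log\|F\|^2$ is plurisubharmonic and nonpositive on $U$. We have just shown that $\sup_{K_1}u\ge-C$, uniformly in $k$ and $t$. At real parameters $u=\Xi^{-1}\log S$. Proposition 16 and Markov's inequality give the result. ▷

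*Proof of Corollary 3 –* Fix a compact set $K$ and put $Y_t:=-\Xi^{-1}\log S$. Theorem 2 shows that $\int_KY_t$ is bounded in $t$. By Fatou's lemma, $\liminf_jY_{2^j}<\infty$ almost everywhere.

The Borel–Cantelli lemma, with $A=2\kappa^{-1}\log j$, gives $Y_{2^j}=O(\log j)$ almost everywhere. This extends to all large times, because $S$ is monotone and doubling $t$ at most doubles $\Xi$. Together with Theorem 1, these bounds give the exponent $1/2$. ▷

## 5 – Exclusion processes

Here $\chi=\rho(1-\rho)$. The functions $\prod_{x\in A}(\eta_x-\rho)/\sqrt\chi$, indexed by the finite sets $A\subset\mathbb Z^d$, form an orthonormal basis of $\mathcal F:=L^2(\nu)$. We identify $f\in\mathcal F$ with its coefficients $f(A)$.

The fibre $\mathcal F_k$ consists of the functions of nonempty finite sets such that $f(A+x)=e^{ik\cdot x}f(A)$. Its norm is the $\ell^2$ norm over translation classes. Set $w(\{x\}):=e^{ik\cdot x}$, with $w=0$ on larger sets, and
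$$
\nabla_\alpha f(B):=\big(f(B\cup e_\alpha)-f(B\cup0)\big)\,\mathbf 1_{0,e_\alpha\notin B}.
$$
The Dirichlet form is $\frac12\sum_{x,\alpha}\nu[\tau_xc_\alpha\,|f(\eta^{x,x+e_\alpha})-f(\eta)|^2]$. As in Proposition 5, its fibres are the forms $\langle\nabla f,c\nabla f\rangle$, and (2.3)–(2.5) hold. Moreover
$$
H_0f(A)=\sum_{A'}\big(f(A)-f(A')\big),
$$
where $A'$ is obtained by moving one point of $A$ to a vacant neighbouring site. In particular $H_0$ preserves the cardinality $|A|$.

**13 – Lemma.** *On functions of $n$-point sets one has $H_0\ge\omega(k)/n$.*

*Proof –* Fix $\alpha$ and order $\mathbb Z^d$ lexicographically, starting with the coordinate $\alpha$. We pass from $A$ to $A+e_\alpha$ by moving the points one at a time, from the largest to the smallest. When $x$ moves, the other points form the set
$$
B_x:=\{y\in A\,;\,y<x\}\cup\{y+e_\alpha\,;\,y\in A,\ y>x\},
$$
which contains neither $x$ nor $x+e_\alpha$. By the Cauchy–Schwarz inequality,
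$$
|e^{ik^\alpha}-1|^2\,|f(A)|^2\le n\sum_{x\in A}|\nabla_\alpha f(B_x-x)|^2 .
$$
One recovers $A-x$ from $B_x-x$ by moving back the points larger than $0$. So no term is repeated when we sum over the translation classes of $A$. We then sum over $\alpha$. ▷

In dimension one this bound is attained by Bethe's bound states [4].

**14 – Lemma.** *Let $d=1$, $k\ne0$, and $u_j:=(1-\frac jn)e^{ik}+\frac jn$ for $0\le j\le n$. The function*
$$
g(\{x_1<\dots<x_n\}):=e^{ikx_1}\prod_{j=1}^{n-1}u_j^{\,x_{j+1}-x_j-1}
$$
*satisfies $H_0g=\frac{\omega(k)}n\,g$ and $\|g\|^2\le e^{2n}\omega(k)^{1-n}$.*

*Proof –* By continuity in $k$, we may assume that no $u_j$ vanishes. Set $v:=u_{j-1}-u_j=(e^{ik}-1)/n$. A move of $x_j$ to the right contributes $-v/u_j$ to $H_0g/g$, and a move to the left contributes $v/u_{j-1}$.

The point $x_j$ can move right exactly when $x_{j+1}$ can move left, and these two contributions cancel. The remaining terms give $v/u_0-v/u_n=\omega(k)/n$.

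Finally $1-|u_j|^2=\frac jn(1-\frac jn)\,\omega(k)$, so
$$
\|g\|^2=\prod_{j=1}^{n-1}(1-|u_j|^2)^{-1}=(n^n/n!)^2\,\omega(k)^{1-n}.\qquad▷
$$

*Proof of Theorem 4 –* For the upper bound, fix an integer $M\ge1$ and take
$$
V:=e^{\beta\min(|B|,M)}\ \text{ on }\mathcal F,\qquad W:=e^{\beta\min(|A|-1,M)}\ \text{ on }\mathcal F_k .
$$
Then $\nabla W=V\nabla$. Multiplication by $\mathbf 1_{\eta_x=j}$ is a sum of three contractions, which change $|B|$ by $-1$, $0$ and $1$. Conjugation by $V$ therefore changes it by at most $2(e^\beta-1)$ in norm. Summing as in Proposition 11 gives $\|Vc_\alpha V^{-1}-c_\alpha\|\le C\beta$.

By Lemma 13, the last hypothesis of Lemma 6 holds with $\lambda=\omega(k)/M$ and $h=\beta M$. For a fixed small $\beta$ we obtain
$$
S(k,t)\le e^{-c_-\omega(k)t/M}+e^{-2\beta M}.
$$
We choose $M=\lceil\sqrt{\omega(k)t}\,\rceil$ and remove the resulting factor $2$ by concavity, as in the proof of Theorem 1.

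For the lower bound, let $n\ge2$, $|k|^2t\ge2$ and $b:=\prod_{x=2}^{n}(1-\eta_x)$. On $(n-1)$-point sets, $b$ has a single nonzero coefficient, namely $b(\{2,\dots,n\})=(-\sqrt\chi)^{n-1}$. The function $g$ of Lemma 14 satisfies
$$
\nabla g(\{2,\dots,n\})=e^{ik}-u_1=(e^{ik}-1)/n .
$$
By (2.6),
$$
|\langle g,F'[b]\rangle|=\chi^{\frac{n-1}2}\,\frac{\omega(k)}n\int_0^\tau e^{-s\omega(k)-(\tau-s)\omega(k)/n}ds\ \ge\ \frac{\kappa}{n}\,\chi^{\frac{n-1}2}\,e^{-\tau|k|^2/n}.
$$
Dividing by $\|g\|$ gives
$$
\|F'[b]\|^2\ge(|k|/C)^{2n}\,e^{-|k|^2t/n}.
$$
Since $F'[b]$ is the coefficient of $\varepsilon r^{n-1}$ in $F$, this estimate replaces Proposition 12(b). The two proofs of Section 4.2 then apply with $m=n-1$. ▷

## A – Appendix

### A.1 – Occupation projections.

The functions $\phi_j:=\mathbf 1_{\eta_x=j}/\sqrt{\nu(\eta_x=j)}$ form an orthonormal basis of the one-site Poisson space, and $(a_x+\sqrt\rho)\phi_j=\sqrt j\,\phi_{j-1}$. So $e^{X_z}$ acts on this factor as the displacement operator of a harmonic oscillator.

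We recall its matrix elements from Cahill & Glauber [5]. One has $\langle\phi_l,e^{X_z}\phi_l\rangle=e^{-|z|^2/2}L_l(|z|^2)$, where $L_l$ is the Laguerre polynomial. The element $\langle\phi_l,e^{X_z}\phi_{l'}\rangle$ is a radial function times $e^{i(l-l')\arg z}$. Since $\int_0^\infty e^{-s}L_j(s)L_l(s)\,ds=\delta_{jl}$, comparing matrix elements gives
$$
\mathbf 1_{\eta_x=j}=\frac1\pi\int_{\mathbb C}e^{-|z|^2/2}L_j(|z|^2)\,e^{X_z}\,d^2z .\tag{A.1}
$$

### A.2 – Plurisubharmonic functions on the real subspace.

The following statement is a form of Cartan's classical lemma. We include a proof.

**15 – Lemma.** *There are absolute constants $C,\kappa>0$ such that $\int_{-1/2}^{1/2}e^{-\kappa v(x)}dx\le C$ whenever $v\le0$ is subharmonic on the unit disc and $v(\zeta_0)\ge-1$ for some $|\zeta_0|\le\frac12$.*

*Proof –* The Riesz decomposition reads $-v=h+\int G(\cdot,\zeta)\,d\mu(\zeta)$, where $h\ge0$ is harmonic and $G$ is the Green function of the disc. For $|x|\le\frac12$, Harnack's inequality gives $h(x)\le9$. One also has
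$$
G(x,\zeta)\le C_1\,G(\zeta_0,\zeta)\log\frac4{|x-\zeta|}.
$$
For $|\zeta|\le\frac34$ this holds because $G(\zeta_0,\zeta)$ is bounded below. For $|\zeta|>\frac34$ it follows from Harnack's inequality.

The measure $d\mu':=G(\zeta_0,\cdot)\,d\mu$ has mass at most $1$. Jensen's inequality gives
$$
e^{-v(x)/(2C_1)}\le C\Big(1+\int|x-\zeta|^{-1/2}d\mu'(\zeta)\Big),
$$
and we integrate in $x$. ▷

**16 – Proposition.** *Let $U\subset\mathbb C^N$ be open and connected, and let $K_1\subset U$ and $K\subset U\cap\mathbb R^N$ be compact. There are $C,\kappa>0$ such that $\int_Ke^{-\kappa u}\,dx\le C$ for every plurisubharmonic $u\le0$ on $U$ with $\sup_{K_1}u\ge-1$.*

*Proof –* By a finite covering, we may assume that $K$ is a real ball $B(x_0,r)$ and that the complex ball $B(x_0,8r)$ lies in $U$.

A sequence of nonpositive subharmonic functions on $U$ either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{\rm loc}$ [14, Theorem 4.1.9]. Our functions therefore form a bounded set in $L^1_{\rm loc}$. So each of them satisfies $u(x_1+iy)\ge-C$ at some point $x_1+iy$ of the complex ball $B(x_0,r)$.

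Let $e$ be a real unit vector with $y=|y|e$. We apply Lemma 15 to a fixed multiple of $\zeta\mapsto u(x_1+2r\zeta e)$. This gives a real point $x_2$ with $|x_2-x_0|\le2r$ and $u(x_2)\ge-C$.

We now apply Lemma 15 to a fixed multiple of $\zeta\mapsto u(x_2+6r\zeta e')$, for every real unit vector $e'$. Integration in polar coordinates bounds the integral of $e^{-\kappa u}$ over the real ball $B(x_2,3r)$, which contains $K$. ▷

## References

1. S. Agmon, *Lectures on exponential decay of solutions of second-order elliptic equations*. Princeton University Press, 1982.
2. H. van Beijeren, Mode-coupling theory for purely diffusive systems. *J. Stat. Phys.* 35 (1984).
3. L. Bertini & B. Zegarlinski, Coercive inequalities for Kawasaki dynamics: the product case. *Markov Process. Related Fields* 5 (1999).
4. H. Bethe, Zur Theorie der Metalle I. *Z. Phys.* 71 (1931).
5. K. E. Cahill & R. J. Glauber, Ordered expansions in boson amplitude operators. *Phys. Rev.* 177 (1969).
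6. X. Chen-Lin, L. V. Delacrétaz & S. A. Hartnoll, Theory of diffusive fluctuations. *Phys. Rev. Lett.* 122 (2019).
7. J.-M. Combes & L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators. *Comm. Math. Phys.* 34 (1973).
8. L. V. Delacrétaz, Heavy operators and hydrodynamic tails. *SciPost Phys.* 9 (2020), 034.
9. L. V. Delacrétaz, Boulder lectures on thermal dynamics and hydrodynamic EFTs. arXiv:2606.02391.
10. T. Funaki, Equilibrium fluctuations for lattice gas. In *Itô's stochastic calculus and probability theory*, Springer, 1996.
11. A. Giunti, C. Gu & J.-C. Mourrat, Quantitative homogenization of interacting particle systems. *Ann. Probab.* 50 (2022).
12. C. Gu & L. Yang, Relaxation to equilibrium of conservative dynamics II: non-gradient exclusion processes. arXiv:2509.20797.
13. M. Herman, Une méthode pour minorer les exposants de Lyapounov et quelques exemples montrant le caractère local d'un théorème d'Arnold et de Moser sur le tore de dimension 2. *Comment. Math. Helv.* 58 (1983).
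14. L. Hörmander, *The analysis of linear partial differential operators I*. Springer, 1983.
15. E. Janvresse, C. Landim, J. Quastel & H.-T. Yau, Relaxation to equilibrium of conservative dynamics I: zero-range processes. *Ann. Probab.* 27 (1999).
16. T. Kato, *Perturbation theory for linear operators*, 2nd edition. Springer, 1976.
17. C. Kipnis & C. Landim, *Scaling limits of interacting particle systems*. Springer, 1999.
18. C. Landim, S. Olla & S. R. S. Varadhan, Symmetric simple exclusion process: regularity of the self-diffusion coefficient. *Comm. Math. Phys.* 224 (2001).
19. G. Last & M. Penrose, *Lectures on the Poisson process*. Cambridge University Press, 2017.
20. E. McCulloch, J. A. Jacoby, C. von Keyserlingk & S. Gopalakrishnan, Subexponential decay of local correlations from diffusion-limited dephasing. arXiv:2504.05380.
21. A. Raj, P. Glorioso, S. Gopalakrishnan & V. Oganesyan, Diffusion cascade in a model of interacting random walkers. arXiv:2412.05222.
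22. M. E. Schonbek, $L^2$ decay for weak solutions of the Navier–Stokes equations. *Arch. Rational Mech. Anal.* 88 (1985).
23. H. Spohn, *Large scale dynamics of interacting particles*. Springer, 1991.
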